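\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\del}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Ima}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Hodge cohomology in degree two\\ under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider harmonic two-forms on a complete $n$-manifold with nonnegative
Ricci curvature, assuming nothing about the full curvature tensor or the
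structure at infinity. We prove that the map from $L^2$ harmonic two-forms
to de Rham cohomology has a kernel of dimension at most $n-\alpha$, where
$\alpha$ is the order of volume growth. Hodge cohomology in degree two is
therefore finite dimensional whenever the second Betti number is finite.
The same holds for closed and coclosed two-forms with a given rate of
polynomial growth, which extends the finiteness theorem of Colding and
Minicozzi to forms of all degrees in dimensions up to five. We also bound
the first positive eigenvalue on one-forms of a closed manifold from below
in terms of the dimension, diameter, volume and a lower Ricci bound. The
kernel bound parallels the Hodge theorem of Hausel, Hunsicker and Mazzeo for
fibred boundary metrics. A Poincar\'e inequality for one-forms, valid up to
finite codimension, takes the place of the fibration at infinity.
\end{abstract}

\section{Introduction}

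On a closed Riemannian manifold, harmonic forms are counted by the Betti
numbers. On a complete noncompact manifold $(M,g)$, the Hodge cohomology
$L^2\calH^*(M)$, which consists of the closed and coclosed $L^2$ forms, can
be infinite dimensional even if $M$ is contractible. This happens in degree
two on hyperbolic four-space. A basic problem is to decide whether
nonnegative curvature brings this space back under topological control; see
\cite{Do}, \cite{An1}, \cite{EF} for early work.

When $\Ric\geq 0$, the problem is well understood in degrees $0$ and $1$.
There are no $L^2$ harmonic forms \cite{Ya}, and those with a given rate of
polynomial growth form a finite dimensional space, by Colding--Minicozzi
\cite{CM} and Li \cite{Li}. These results use the Bochner formula, which in
degree two involves the Weyl tensor. Vanishing is then false, since the
Taub--NUT metric on $\RR^4$ has an $L^2$ harmonic two-form. The available
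finiteness theorems require further hypotheses, such as control of the
curvature operator \cite{Ca1}, \cite{CS} or a model for the metric at
infinity \cite{Ca2}, \cite{HHM}. To our knowledge, it has been open whether
$L^2\calH^2$ is finite dimensional for a complete metric on $\RR^4$ with
nonnegative Ricci curvature, or even nonnegative sectional curvature.

This paper settles the problem in degree two, in every dimension. Manifolds
are connected and have dimension $n\geq2$, and coefficients are real. Fix
$p\in M$, write $B(r)=B(p,r)$ and $V(r)=\vol B(r)$, and put
\[
\alpha=\limsup_{r\to\infty}\frac{\log V(r)}{\log r}.
\]
If $M$ is noncompact and $\Ric\geq0$, then $1\leq\alpha\leq n$.

\begin{theorem}\label{th:L2}
Let $(M,g)$ be a complete noncompact $n$-manifold with $\Ric\geq 0$. Then
\[
\dim\ker\big(L^2\calH^2(M)\longrightarrow H^2(M)\big)\ \leq\ n-\alpha .
\]
In particular $\dim L^2\calH^2(M)\leq b_2(M)+n-1$, and $L^2\calH^2(M)$
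injects into $H^2(M)$ when $\alpha>n-1$.
\end{theorem}

In each dimension $n\geq4$ there is an example with $\alpha=n-1$ for which
equality holds. Finiteness also extends beyond $L^2$. For $\nu\geq0$, say
that a form $\omega$ has {\it growth $\nu$} if
$\int_{B(r)}|\omega|^2=O(r^\nu)$ as $r\to\infty$. When $\Ric\geq0$, a form of
pointwise polynomial growth has growth $\nu$ for some $\nu$.

\begin{theorem}\label{th:poly}
Let $(M,g)$ be as in Theorem \ref{th:L2}. The exact, coclosed two-forms of
growth $\nu$ form a space of dimension at most $C^{1+\nu}$, where $C$
depends only on $n$.
\end{theorem}

In low dimensions, duality reduces every degree to $0$, $1$ or $2$.

\begin{corollary}\label{cor:five}
Let $M$ be complete, noncompact and oriented, with $\Ric\geq0$, $n\leq5$ and
$b_2(M)<\infty$. Then in every degree, and for every $\nu$, the solutions of
$\Delta\omega=0$ of growth $\nu$ form a finite dimensional space. In
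particular, $L^2\calH^*(M)$ is finite dimensional. These conclusions hold
for every complete manifold of nonnegative sectional curvature and dimension
at most five.
\end{corollary}

\begin{corollary}\label{cor:four}
Let $M$ be a complete noncompact oriented four-manifold with $\Ric\geq0$,
and let $I=\Ima\big(H^2_c(M)\to H^2(M)\big)$. Then $L^2\calH^2(M)$ is finite
dimensional if and only if $I$ is, and in that case
\[
\dim I\ \leq\ \dim L^2\calH^2(M)\ \leq\ \dim I+2\lfloor 4-\alpha\rfloor .
\]
If in addition $\alpha>3$, then $\omega\mapsto[\omega]$ is an isomorphism
$L^2\calH^2(M)\to I$.
\end{corollary}

The method also applies to closed manifolds. Honda and Mondino \cite{HM}
proved the next statement for $n=4$ under a two-sided Ricci bound, and left
the general case open.

\begin{theorem}\label{th:gap}
Let $M$ be a closed $n$-manifold with $\Ric\geq-(n-1)$, diameter at most
$d_0$ and volume at least $v_0>0$. Then the first positive eigenvalue of the
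Hodge Laplacian on one-forms is at least $c(n,d_0,v_0)>0$. If $n\leq4$, the
same is true in every degree.
\end{theorem}

A model case appears in the work of Hausel, Hunsicker and Mazzeo \cite{HHM}.
For an end which fibres over a cone, they compute Hodge cohomology in two
stages. First they identify it in terms of cohomology with weights near a
critical value. Then they compare weighted and ordinary cohomology, and find
that the difference is carried by the cross-section of the cone and by the
fibre which collapses at infinity. In degree two, if the cross-section has
$b_1=0$ and the fibre is a torus, this bounds the kernel in Theorem
\ref{th:L2} by the dimension of the torus, which is $n-\alpha$.

Our proof has two analogous stages. In our setting there is no fibration, and its
cohomology is replaced by the following estimate. For a one-form $a$ and a
bounded open set $U$, set
\[
[a]_U=\inf_h\|a-dh\|_{L^2(U)},
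\]
where $h$ runs over the locally Lipschitz functions on $U$.

\begin{theorem}\label{th:poinc}
Given $n$, $k\geq1$ and $\e\in(0,1)$, there is a constant $A\geq1$, and for
each $R\geq1$ a constant $\Lambda=\Lambda(n,k,\e,R)\geq1$, with the
following property. Let $M$ be a complete $n$-manifold, let $p\in M$ and
$r>0$, and suppose that
\begin{equation}
\Ric\geq-(Rr)^{-2},\qquad V(Rr)\geq A\,R^{\,n-k+\e}\,V(r).
\label{eq:hyp}
\end{equation}
Then every $k$-dimensional space of smooth one-forms on $M$ contains an
element $a\neq0$ such that
\begin{equation}
[a]_{B(r/\Lambda)}\leq\Lambda\, r\,\|da\|_{L^2(B(\Lambda r))}.
\label{eq:poinc}
\end{equation}
\end{theorem}

Thus each independent failure of the Poincar\'e inequality costs one power
of volume growth. It is essential that $A$ does not depend on $R$.

The plan is as follows. Section 2 contains the reduction to the critical
weight and other preliminaries. In \S3 we recall the covering space argument
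for closed forms, which serves as a model. The analysis needed for forms
which are not closed is in \S4. Theorem \ref{th:poinc} is proved in \S5, and
the remaining results in \S6. We compare them with earlier work in \S7 and
give examples in \S8.

\section{Cohomologies and periods}

Throughout, $\delta$ is the codifferential and $\Delta=d\delta+\delta d\geq0$.
Paths are piecewise smooth, $\ell(\gamma)$ is the length of $\gamma$, and
functions are integrated along paths with respect to arclength.

\subsection{The critical weight}

In \cite{HHM}, Hodge cohomology injects into weighted cohomology because an
$L^2$ harmonic form vanishes if it has a primitive which grows only about one
order faster than $L^2$. We use this in the following form, where the
primitive is allowed to change from ball to ball.

\begin{proposition}\label{pr:weight}
Let $M$ be complete and noncompact, and let $\calA\neq0$ be a finite
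dimensional space of smooth one-forms which $d$ maps injectively into
$L^2\calH^2(M)$. Then $r^{-1}[a]_{B(r)}\to\infty$ as $r\to\infty$, uniformly
over $a\in\calA$ with $\|da\|_{L^2(M)}=1$.
\end{proposition}

\begin{proof}
Let $\omega=da$. Choose $\chi\in C_c^\infty(B(r))$ with $0\leq\chi\leq1$,
$\chi=1$ on $B(r/2)$ and $|d\chi|\leq4/r$. Since $\delta\omega=0$, for any
$h$ we have
\[
\int\chi|\omega|^2=\langle a-dh,\delta(\chi\omega)\rangle
=-\langle a-dh,\iota_{\nabla\chi}\omega\rangle .
\]
Hence
$\int_{B(r/2)}|\omega|^2\leq 4r^{-1}[a]_{B(r)}\|\omega\|_{L^2(M\setminus B(r/2))}$.
The left side tends to $1$ and the last factor to $0$, uniformly on the unit
sphere of $d\calA$.
\end{proof}

\subsection{From periods to primitives}

\begin{proposition}\label{pr:gauge}
Let $U$ be a connected open set, $b$ a smooth one-form and $\mu\geq0$ a
bounded Borel function on $U$. If $|\int_\gamma b|\leq\int_\gamma\mu$ for
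every closed curve $\gamma$ in $U$, then there is a locally Lipschitz
function $h$ on $U$ with $|b-dh|\leq\mu$ almost everywhere.
\end{proposition}

\begin{proof}
Fix $o\in U$ and let $h(x)$ be the infimum of $\int_\gamma b+\int_\gamma\mu$
over paths in $U$ from $o$ to $x$. Closing up these paths by a fixed one
shows that $h(x)>-\infty$. For every path $\gamma$ in $U$ from $x$ to $y$,
concatenation with $\gamma$ and with its reverse gives
\[
\Big|h(y)-h(x)-\int_\gamma b\Big|\leq\int_\gamma\mu .
\]
So $h$ is locally Lipschitz. The bound follows by differentiating along
almost every line of a coordinate chart, in a countable dense set of
directions.
\end{proof}

\subsection{Comparison geometry}

Besides the Bishop--Gromov and Laplacian comparison theorems, we use four
standard estimates. Suppose that $M$ is complete and $\Ric\geq-Kr^{-2}$. The
constants depend only on $n$ and $K$.

\begin{itemize}
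\item[(a)] (Li--Yau \cite{LY}.) The kernel of $e^{-t\Delta}$ on functions is
at most $C/\vol B(x,r)$ at $(x,y)$, for all $y$ and $r^2\leq t\leq3r^2$.
\item[(b)] (Cheeger--Colding \cite{CC}.) For continuous $e\geq0$,
\[
\int_{B(r)\times B(r)}\Big(\inf_\gamma\int_\gamma e\Big)\,dx\,dy
\leq C\,r\,V(r)\int_{B(2r)}e,
\]
where $\gamma$ runs over the minimizing geodesics from $x$ to $y$.
\item[(c)] (Buser \cite{Bu}.) If $\bar h$ is the mean of $h$ on $B(r)$, then
$\|h-\bar h\|_{L^2(B(r))}\leq Cr\|dh\|_{L^2(B(r))}$.
\item[(d)] (Li--Schoen \cite{LS}.) If $h\geq0$ is subharmonic on $B(r)$, then
$\sup_{B(r/2)}h^2\leq CV(r)^{-1}\int_{B(r)}h^2$.
\end{itemize}

\section{Review of the closed case}

For closed forms, Theorem \ref{th:poinc} is a bound on a local first Betti
number, and the argument goes back to Milnor \cite{Mi} and Anderson
\cite{An2}. We recall it as a guide; it is not used later.

Let $a=(a^1,\dots,a^k)$ be closed and $\Ric\geq0$. Let $P(t)\subset\RR^k$ be
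the finite set of periods $\int_\gamma a$ of loops at $p$ of length at most
$t$, and suppose that $P(2)$ spans $\RR^k$. Take as a basis $k$ elements of
$P(2)$ whose determinant is largest in absolute value. By Cramer's rule all
elements of $P(2)$ then have coordinates in $[-1,1]$. The translates of
$P(2)$ by $(3\ZZ)^k$ are disjoint, so $\#P(CR)\geq R^k\,\#P(2)$ for $R\geq1$.
On the smallest covering on which $a$ is exact, the unit ball about a lift of
$p$ has volume at most $\#P(2)\,V(1)$, while the ball of radius $CR+R$ has
volume at least $\#P(CR)\,V(R)$. The Bishop--Gromov inequality on this
covering gives
\[
R^k\,V(R)\leq C R^n\,V(1).
\]

The covering is a leaf of the distribution $dw=a$ on $M\times\RR^k_w$. When
$da\neq0$ there are no leaves. We shall instead solve the heat equation along
the distribution, and replace volume comparison by a Harnack inequality. The
main difficulty is that $da$ is small only in $L^2$. It may be very large on
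a small set, as it is near the core of a Taub--NUT space seen from far away.
So the error in the Harnack inequality must be an explicit function with an
integral bound, and lengths of loops must be weighted by that function.

\section{The horizontal heat equation}

In this section $M$ is complete, $R\geq1$ and $\Ric\geq-R^{-2}$. We fix smooth
one-forms $a=(a^1,\dots,a^k)$, with no condition at infinity, and put
$\omega^j=da^j$. Norms of tuples are Euclidean; for instance
$|\omega|^2=\sum|\omega^j|^2$.

\subsection{The horizontal Laplacian}

On $M\times\RR^k$ let $Z_j=\del/\del w_j$. For tensors on $M$ depending on the
parameter $w$, define
\[
D=\nabla+\sum_j a^j\otimes Z_j,\qquad \calL=\operatorname{tr}D^2 .
\]
Both commute with each $Z_j$, and $\calL=-\Delta$ on functions independent of
$w$. A path $\gamma$ in $M$ lifts to $M\times\RR^k$ by $\dot w=a(\dot\gamma)$,
and the derivative of a function $f$ along the lift is $Df(\dot\gamma)$. In an
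orthonormal frame,
$[D_i,D_l]=[\nabla_i,\nabla_l]+\sum_j\omega^j_{il}Z_j$. Using this twice, and
summing over repeated indices,
\[
D_iD_iD_lf=D_l\calL f+\Ric_{li}D_if+2\omega^j_{il}D_iZ_jf-(\delta\omega^j)_l\,Z_jf .
\]
Therefore
\begin{equation}
\begin{split}
\tfrac12\calL|Df|^2={}&|D^2f|^2+\langle Df,D\calL f\rangle+\Ric(Df,Df)\\
&+2\sum_j\omega^j(DZ_jf,Df)-\sum_j\langle\delta\omega^j,Df\rangle Z_jf .
\end{split}
\label{eq:bochner}
\end{equation}

We call a smooth solution $u$ of $\del_tu=\calL u$ on
$(0,\infty)\times M\times\RR^k$ {\it admissible} if $0\leq u\leq1$,
$|Zu|\leq u$, and $Du$ and $\del_tu$ tend to zero as $|w|\to\infty$, locally
uniformly in $(t,x)$. Set $\psi(w)=\exp(-\sqrt{1+|w|^2})$, so that
$|Z\psi|\leq\psi$.

\begin{proposition}\label{pr:sol}
Let $\phi:M\to[0,1]$ be Lipschitz, compactly supported and not identically
zero, and let $h$ be an $\RR^k$-valued Lipschitz function near its support.
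Put $u_0(x,w)=\phi(x)\psi(w-h(x))$. Then there is an admissible solution $u$
with
\begin{align}
\int_{\RR^k}u(t,x,w)\,dw&\leq\|\psi\|_{L^1}\,(e^{-t\Delta}\phi)(x),
\label{eq:mass}\\
\langle u(1),u_0\rangle&\geq\|u_0\|^2\exp\big(-\|Du_0\|^2/\|u_0\|^2\big),
\label{eq:jensen}
\end{align}
where the second line refers to $L^2(M\times\RR^k)$.
\end{proposition}

\begin{proof}
The Fourier transform in $w$ turns $-\calL$ into the family of magnetic
Laplacians $(d+i\lambda\cdot a)^*(d+i\lambda\cdot a)$, $\lambda\in\RR^k$.
Their Friedrichs extensions define a nonpositive self-adjoint realization of
$\calL$, whose form domain contains $u_0$. Let $u(t)=e^{t\calL}u_0$. Then
(\ref{eq:jensen}) follows from the spectral theorem and Jensen's inequality.

All $w$-derivatives of $u_0$ are in $L^2$. Hence, for all $i$ and $m$, the
function $\del_t^i(\calL+\sum Z_j^2)^mu$ is continuous in $t>0$ with values in
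$L^2$. The operator $\calL+\sum Z_j^2$ is elliptic and its coefficients do not
depend on $w$. By interior estimates, $u$ is smooth and all its derivatives
tend to zero as $|w|\to\infty$, locally uniformly in $(t,x)$.

Let $X$ be Brownian motion on $M$ with generator $-\Delta$; it does not
explode, because $\Ric$ is bounded below. The Feynman--Kac--It\^o formula for
the magnetic semigroups, see \cite{Gu}, says that
\[
u(t,x,w)=\mathbb E_x\,u_0\Big(X_t,\ w+\int_0^ta(\circ\,dX)\Big)
\]
almost everywhere, with a Stratonovich integral. It gives $0\leq u\leq1$ and
$u(t,x,w+w')\leq e^{|w'|}u(t,x,w)$, so $u$ is admissible. It also gives
equality in (\ref{eq:mass}) for almost every $x$. The inequality for every
$x$ follows by Fatou's lemma.
\end{proof}

\subsection{The gradient estimate}

A smooth function $\kappa\geq0$ is a {\it majorant} for $a$ on an open set if
\[
(\Delta+R^{-2})\kappa\ \geq\ q:=|\omega|^2+R^2|\delta\omega|^2
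\]
there. If $T:\RR^k\to\RR^l$ is linear with norm at most $s$, then $s^2\kappa$
is a majorant for $Ta$.

\begin{proposition}\label{pr:LY}
Let $\e\in(0,1)$, $\theta\in(0,1]$ and $S\geq R^2/\theta$, and let $\kappa$ be
a majorant for $a$ on $B(2S)$. Let $u$ be admissible, and put
\[
f=\log(u+\theta),\qquad \sigma=(R^{-2}+\kappa/\theta)^{1/2}.
\]
Then on $(0,3R^2]\times B(S)\times\RR^k$,
\begin{equation}
\tfrac12|Df|^2-\del_tf\ \leq\ \frac{n+\e}{2t}+C\sigma^2,
\qquad C=C(n,\e).
\label{eq:LY}
\end{equation}
\end{proposition}

\begin{proof}
Write $v=u+\theta$, so that $\theta\leq v\leq2$, $|Zf|\leq1$ and
$\del_tf=\calL f+|Df|^2$. The operator
$\Box=\del_t-\calL-2\langle Df,D\,\cdot\,\rangle$ satisfies
$(\del_t-\calL)(vG)=v\,\Box G$ for any function $G$. It annihilates $\del_tf$
and each $Z_jf$, so $\Box|Zf|^2=-2|DZf|^2$. With $P=|Df|\,|DZf|$, formula
(\ref{eq:bochner}) gives
\[
\Box|Df|^2\leq-2|D^2f|^2+2R^{-2}|Df|^2+4|\omega|P+2|\delta\omega|\,|Df| .
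\]

Choose $\eta\in(0,1/8)$ so that $N:=n(1+2\eta)^2/(1-8\eta)\leq n+\e$, and set
\[
G=\big(1+\eta|Zf|^2\big)|Df|^2-(1+2\eta)\,\del_tf .
\]
The first factor lies between $1$ and $2$. Its purpose is to produce a
negative multiple of $P^2$. By the product rule,
\[
\Box G\leq-2|D^2f|^2+4R^{-2}|Df|^2+8|\omega|P+4|\delta\omega||Df|
-2\eta P^2+8\eta P|D^2f|,
\]
where the last term bounds $-2\eta\langle D|Zf|^2,D|Df|^2\rangle$. We use
\begin{gather*}
8|\omega|P\leq\eta P^2+16\eta^{-1}|\omega|^2,\qquad
8\eta P|D^2f|\leq\eta P^2+16\eta|D^2f|^2,\\
4|\delta\omega||Df|\leq2R^2|\delta\omega|^2+2R^{-2}|Df|^2,
\end{gather*}
and obtain
\[
\Box G\leq-(2-16\eta)|D^2f|^2+6R^{-2}|Df|^2+16\eta^{-1}q .
\]
Now $|D^2f|^2\geq(\calL f)^2/n$ and $-(1+2\eta)\calL f\geq G+\eta|Df|^2$. So
wherever $G>0$,
\begin{equation}
\begin{split}
\Box G&\leq-\frac2N\big(G^2+\eta^2|Df|^4\big)+6R^{-2}|Df|^2+\frac{16}{\eta}q\\
&\leq-\frac2N\big(G^2-c_0^2R^{-4}\big)+\frac{16}{\eta}q,
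\qquad c_0=\frac{3N}{2\eta}.
\end{split}
\label{eq:boxG}
\end{equation}

Fix $t_0\in(0,3R^2)$. The function $y(t)=N/(2(t-t_0))+c_0R^{-2}$ satisfies
$y'\geq-\frac2N(y^2-c_0^2R^{-4})$ for $t>t_0$. Define
\[
Y=v\,(G-y)-32\,\eta^{-1}e^{t/R^2}\kappa .
\]
Over $B(2S)$ we have $(\del_t-\calL)(e^{t/R^2}\kappa)\geq q$. At a point of
this region where $Y>0$ we have $G-y\geq Y/v>0$, and (\ref{eq:boxG}) gives
\begin{equation}
(\del_t-\calL)Y\leq-\frac2N\,v\,(G^2-y^2)\leq-\frac2N\,v\,(G-y)^2\leq-\frac{Y^2}{N}.
\label{eq:Y}
\end{equation}

Let $\chi$ be the usual cutoff function of the distance from $p$, equal to $1$
on $B(S)$ and to $0$ outside $B(2S)$. Since $S\geq1$, Laplacian comparison
gives $|d\chi|^2\leq C\chi/S$ and $\Delta\chi\leq C/S$. The cut locus is
handled by Calabi's barrier argument, as in \cite{LY}. By admissibility, $G$
is bounded on $[t_0,3R^2]\times\overline{B(2S)}\times\RR^k$ and tends to zero
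uniformly as $|w|\to\infty$. Thus $Y<0$ when $t$ is close to $t_0$, and also
when $|w|$ is large. If $\chi Y$ is positive somewhere, it therefore attains a
positive maximum. At that point $DY=-Y\,d\chi/\chi$, and by (\ref{eq:Y}),
\[
0\leq(\del_t-\calL)(\chi Y)
\leq-\frac{\chi Y^2}{N}+Y\Delta\chi+2Y\frac{|d\chi|^2}{\chi}
\leq Y\Big(\frac CS-\frac{\chi Y}{N}\Big).
\]
In all cases $Y\leq C/S\leq C\theta R^{-2}$ over $B(S)$. Divide by
$v\geq\theta$ and let $t_0\to0$ to get $G\leq N/(2t)+C\sigma^2$. Dividing this
by $1+2\eta\in[1,2]$ proves (\ref{eq:LY}).
\end{proof}

\begin{corollary}\label{cor:harnack}
In the situation of Proposition \ref{pr:LY}, let $\gamma$ be a path in $B(S)$
from $x$ to $x'$, and let $0<t<t'\leq3R^2$ and $\tau=t'-t$. Then for every $w$,
\[
f(t,x,w)-f\Big(t',x',w+\int_\gamma a\Big)\leq\frac{n+\e}{2}\log\frac{t'}{t}
+C\Big(\frac{\ell(\gamma)^2}{\tau}+\int_\gamma\sigma+\tau\,\sigma(x')^2\Big).
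\]
\end{corollary}

\begin{proof}
Starting at time $t$, follow the lift of $\gamma$ with speed
$|\dot\gamma|=\ell(\gamma)/\tau+\sigma$. This takes time at most $\tau$. Then
remain at the endpoint until time $t'$. By (\ref{eq:LY}), the derivative of
$f$ along this motion at time $s$ is at least
\[
\del_tf-|Df||\dot\gamma|\geq-\tfrac12|\dot\gamma|^2-\frac{n+\e}{2s}-C\sigma^2 .
\]
During the first phase $\sigma\leq|\dot\gamma|$, and the time integral of
$|\dot\gamma|^2$ equals $\ell(\gamma)^2/\tau+\int_\gamma\sigma$. During the
second, the time integral of $\sigma^2$ is at most $\tau\sigma(x')^2$.
\end{proof}

\section{The Poincar\'e inequality}

Theorem \ref{th:poinc} is scale invariant, so we take $r=1$ and
$\Ric\geq-R^{-2}$.

\subsection{Weighted lengths}

In \S5.1 and \S5.2 we suppose given a smooth function $\kappa\geq0$ on $M$ and
a point $o\in B(1)$ such that
\begin{equation}
\int_M\kappa\leq V(1),\qquad\kappa(o)\leq1,\qquad\int_{B(1)}J^2\leq\tfrac14V(1).
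\label{eq:good}
\end{equation}
Here $J(x)$ is the minimum of $\int_\gamma\sqrt\kappa$ over minimizing
geodesics from $o$ to $x$. It is lower semicontinuous and locally bounded. Let
$\ell_\kappa(\gamma)=\int_\gamma(1+\sqrt\kappa)$, and let $d_\kappa$ be the
associated distance. Define a finite seminorm on smooth one-forms by
\[
\per(b)=\sup\Big\{\Big|\int_\gamma b\Big|:\ \gamma\ \mbox{is a loop at $o$ with}\
\ell_\kappa(\gamma)\leq11\Big\}.
\]

\begin{proposition}\label{pr:conc}
Let $b=(b^1,\dots,b^l)$, $1\leq l\leq k$, be smooth one-forms with
$\per(b^j)\leq1$. Then the horizontal heat equation for $b$ has an admissible
solution $u$ such that $u(1,x,w)\geq c$ at some point with $d_\kappa(o,x)<4$,
and
\begin{equation}
\int_{\RR^l}u(3R^2,o,w)\,dw\leq C\,V(1)/V(R).
\label{eq:upper}
\end{equation}
The constants $c,C>0$ depend only on $n$ and $k$.
\end{proposition}

\begin{proof}
The set $U=\{d_\kappa(o,\cdot)<5\}$ is open, connected and contained in
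$B(6)$. Let $\gamma$ be a closed curve in $U$. Traverse it $m$ times, divide
the result into at most $m\ell_\kappa(\gamma)+1$ arcs with $\ell_\kappa\leq1$,
and join the division points to $o$ by paths with $\ell_\kappa<5$. This gives
$m|\int_\gamma b^j|\leq m\ell_\kappa(\gamma)+1$. Let $m\to\infty$ and apply
Proposition \ref{pr:gauge} to obtain $h=(h^1,\dots,h^l)$ on $U$ with
$|b^j-dh^j|\leq1+\sqrt\kappa$.

Let $\phi=\min\{1,(4-d_\kappa(o,\cdot))_+\}$. It has compact support in $U$,
and $|d\phi|\leq1+\sqrt\kappa$. On $B(1)$ we have $d_\kappa(o,\cdot)\leq2+J$,
so by (\ref{eq:good}), $\phi=1$ on at least three quarters of $B(1)$. Take
$u_0$ and $u$ as in Proposition \ref{pr:sol}. Since
\[
Du_0=\psi\,d\phi+\phi\sum_j(Z_j\psi)\,(b^j-dh^j),
\]
the bounds (\ref{eq:good}) and $V(6)\leq CV(1)$ give
\[
\|u_0\|^2\geq cV(1),\qquad\|Du_0\|^2\leq CV(1),\qquad\|u_0\|_{L^1}\leq CV(1).
\]
By (\ref{eq:jensen}), $\langle u(1),u_0\rangle\geq c\|u_0\|_{L^1}$, so
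$u(1)\geq c$ at some point where $u_0>0$. Finally, (\ref{eq:upper}) follows
from (\ref{eq:mass}), \S2.3(a) and $\vol B(o,R)\geq cV(R)$.
\end{proof}

\subsection{Counting periods}

The next result replaces the volume count of \S3.

\begin{proposition}\label{pr:count}
There are constants $C_*=C_*(n,k,\e)\geq1$, and $s_0\leq1$ and $S\geq1$
depending on $n,k,\e,R$, with the following property. Let $b$ be as in
Proposition \ref{pr:conc}, and suppose that $s^2\kappa$ is a majorant for $b$
on $B(2S)$, where $s>0$. Let $\gamma_1,\dots,\gamma_l$ be loops at $o$ whose
periods $W_i=\int_{\gamma_i}b$ satisfy $|\sum m_iW_i|\geq1/2$ for all nonzero
$(m_i)\in\ZZ^l$. If $m\geq0$ is an integer with
\begin{equation}
m\,\ell(\gamma_i)\leq R,\qquad s\Big(1+m\int_{\gamma_i}\sqrt\kappa\Big)\leq s_0
\qquad(1\leq i\leq l),
\label{eq:loops}
\end{equation}
then
\begin{equation}
(m+1)^l\,V(R)\leq C_*R^{n+\e}\,V(1).
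\label{eq:count}
\end{equation}
\end{proposition}

\begin{proof}
For $\theta\in(0,1]$ to be chosen, put $s_0=\sqrt\theta/R$ and
$S=6R^2/\theta$. Let $u$ and $(x,w)$ be given by Proposition \ref{pr:conc}. We
apply Corollary \ref{cor:harnack} with the majorant $s^2\kappa$, for which
\[
\sigma\leq R^{-1}\big(1+(s/s_0)\sqrt\kappa\big).
\]
In particular $\sigma\leq1+\sqrt\kappa$ and $\sigma(o)\leq2/R$. All paths below
lie in $B(S)$.

First go from $x$ to $o$ along a path with $\ell_\kappa<4$, between times $1$
and $2$. This gives a point $w_0$ with $f(2,o,w_0)\geq-C$. Next, between times
$2$ and $3R^2$, follow the loop $\gamma=\gamma_1^{m_1}\cdots\gamma_l^{m_l}$,
where $0\leq m_i\leq m$. Here $R^2\leq\tau\leq3R^2$, and (\ref{eq:loops})
gives $\ell(\gamma)\leq lR$ and $\int_\gamma\sigma\leq2l$. Hence
\[
u\Big(3R^2,o,w_0+\sum m_iW_i\Big)+\theta\ \geq\ c_1R^{-n-\e},
\]
where $c_1\in(0,1]$ depends only on $n,k,\e$, and not on $\theta$ or $R$.

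Now choose $\theta=\frac12c_1R^{-n-\e}$. Then $u(3R^2,o,\cdot)\geq\theta$ at
$(m+1)^l$ points whose mutual distances are at least $1/2$. Since
$|Zu|\leq u$, it is at least $\theta/2$ on the disjoint open balls of radius
$1/4$ about these points. Its integral is therefore at least
$c\,(m+1)^l\theta$, and comparison with (\ref{eq:upper}) proves
(\ref{eq:count}).
\end{proof}

\subsection{Proof of Theorem \ref{th:poinc}}

Take $C_*$, $s_0$ and $S$ from Proposition \ref{pr:count}, and put
\[
A=2\cdot11^kC_*,\qquad m_0=\lceil C_*R^{n+1}\rceil,\qquad\rho=\frac{1}{5m_0}.
\]
In the rest of this section, constants may depend on $n,k,\e$ and $R$.

Let $\calA$ be the given space of forms, and let $|\cdot|$ be any Euclidean
norm on $\calA$ with $|a|\geq\|da\|_{L^2(B(4S))}$. It suffices to find
$a\in\calA$ such that
\begin{equation}
|a|=1,\qquad[a]_{B(\rho)}\leq C.
\label{eq:goal}
\end{equation}
Indeed, fix one Euclidean norm $|\cdot|_0$, apply this to
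$|a|^2=\|da\|^2_{L^2(B(4S))}+t|a|_0^2$, rescale the resulting forms to have
$|a|_0=1$, and take a subsequential limit as $t\to0$. The limit satisfies
(\ref{eq:poinc}) with $\Lambda=\max\{4S,1/\rho,C\}$.

\medskip
\noindent{\it Step 1: the majorant and the base point.}
Choose $\chi\in C_c^\infty(B(4S))$ with $0\leq\chi\leq1$ and $\chi=1$ on
$B(3S)$. For $a\in\calA$ put
\[
H=(1+\Delta)^{-1}(\chi\,da),\qquad a'=a-\delta H .
\]
These are smooth forms. Since $M$ is complete,
\[
\|H\|^2+2\|dH\|^2+2\|\delta H\|^2+\|d\delta H\|^2+\|\delta dH\|^2
=\|\chi\,da\|^2\leq|a|^2 .
\]
On $B(3S)$ we have $da'=H+\delta dH$ and $\delta da'=\delta H$. So each of
$a-a'$, $da'$ and $\delta da'$ has norm at most $|a|$ in $L^2(B(3S))$.

Let $a_1,\dots,a_k$ be an orthonormal basis of $\calA$. For $\zeta\in(0,1]$ to
be chosen, define $\beta>0$ by $2kR^4\beta^2=\zeta V(1)$, and let
${\bf a}=\beta(a_1',\dots,a_k')$. The function
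$q=|d{\bf a}|^2+R^2|\delta d{\bf a}|^2$ has integral at most $2kR^2\beta^2$
over $B(3S)$. Choose $\xi\in C_c^\infty(B(3S))$ with $0\leq\xi\leq1$ and
$\xi=1$ on $B(2S)$, and set
\[
\kappa=(\Delta+R^{-2})^{-1}(\xi q)=\int_0^\infty e^{-t/R^2}e^{-t\Delta}(\xi q)\,dt .
\]
This is a majorant for ${\bf a}$ on $B(2S)$, and
$\int_M\kappa\leq\zeta V(1)$.

For $o,x\in B(1)$, the Cauchy--Schwarz inequality gives
$J(x)^2\leq2\inf_\gamma\int_\gamma\kappa$. By \S2.3(b) and
$V(1)\leq CV(\rho)$, the average over $o\in B(\rho)$ of
\[
\kappa(o)+V(1)^{-1}\int_{B(1)}J^2
\]
is at most $C\zeta$. Fix $\zeta$ so that $C\zeta\leq1/4$. Then some
$o\in B(\rho)$ satisfies (\ref{eq:good}).

\medskip
\noindent{\it Step 2: a form with bounded periods.}
Put $C_1=\sqrt k\,(1+R)/s_0$. We claim that
$\per(\lambda\cdot{\bf a})\leq C_1$ for some unit vector $\lambda\in\RR^k$.

Suppose not. The periods of ${\bf a}$ over loops at $o$ with
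$\ell_\kappa\leq11$ then form a bounded spanning subset of $\RR^k$. Choose
$k$ such loops $\gamma_1,\dots,\gamma_k$ for which the absolute value of the
determinant of the periods is at least half of its supremum. Define a matrix
$T$ by $T\int_{\gamma_i}{\bf a}=\frac12e_i$, and let $b=T{\bf a}$. By Cramer's
rule, $\per(b^j)\leq1$ for each $j$. Our supposition then forces each row of
$T$ to have norm at most $1/C_1$. So $s^2\kappa$ is a majorant for $b$, with
$s=s_0/(1+R)$. Condition (\ref{eq:loops}) holds for $m=\lfloor R/11\rfloor$,
and (\ref{eq:count}) gives
\[
(R/11)^k\,V(R)\leq C_*R^{n+\e}V(1).
\]
This contradicts (\ref{eq:hyp}), and proves the claim.

Put $a_*=\lambda\cdot{\bf a}/C_1$. Then $\per(a_*)\leq1$, and $\kappa$ is a
majorant for $a_*$ on $B(2S)$.

\medskip
\noindent{\it Step 3: loops on which $\kappa$ is large.}
We next show that every loop $\gamma$ at $o$ with $\ell(\gamma)\leq5\rho$
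satisfies
\begin{equation}
\Big|\int_\gamma a_*\Big|\leq\frac{1}{2s_0}\Big(1+m_0\int_\gamma\sqrt\kappa\Big).
\label{eq:short}
\end{equation}
Let $s=s_0/(1+m_0\int_\gamma\sqrt\kappa)\leq1$ and $b=sa_*$. If
(\ref{eq:short}) fails, then $|\int_\gamma b|>1/2$. Proposition \ref{pr:count}
then applies with $l=1$ and $m=m_0$, and gives $m_0+1\leq C_*R^{n+\e}$. This is
false by the choice of $m_0$.

\medskip
\noindent{\it Step 4: the primitive.}
Let $\gamma$ be a nonconstant closed curve in $B(\rho)$. We claim that
\begin{equation}
\Big|\int_\gamma a_*\Big|\leq C\int_\gamma\big(1+\sqrt\kappa+J\big).
\label{eq:all}
\end{equation}
After iterating $\gamma$, we may assume that $\ell(\gamma)\geq\rho$. Divide it
into $\lceil\ell(\gamma)/\rho\rceil$ arcs of equal length; this length lies in
$[\rho/2,\rho]$. By averaging over the position of the first division point,
we can choose the division points $x_i$ so that
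$\sum J(x_i)\leq(2/\rho)\int_\gamma J$. Join each $x_i$ to $o$ by a geodesic
realizing $J(x_i)$. This decomposes $\gamma$ into at most $2\ell(\gamma)/\rho$
loops at $o$, each of length at most $5\rho$. Summing (\ref{eq:short}) over
them gives (\ref{eq:all}).

By Proposition \ref{pr:gauge} and (\ref{eq:good}),
\[
[a_*]^2_{B(\rho)}\leq C\int_{B(\rho)}(1+\kappa+J^2)\leq CV(1)\leq C\beta^2 .
\]
The form $a=\sum\lambda_ja_j$ has $|a|=1$ and $a'=C_1a_*/\beta$. Hence
$[a]_{B(\rho)}\leq[a']_{B(\rho)}+1\leq C$. This is (\ref{eq:goal}), and the
proof is complete. \qed

\section{Hodge theorems}

\subsection{$L^2$ harmonic forms}

\begin{proof}[Proof of Theorem \ref{th:L2}]
Suppose that there are $k>n-\alpha$ independent exact forms in
$L^2\calH^2(M)$. Choose a smooth primitive for each, and let $\calA$ be the
span of these. Choose $\e\in(0,1)$ with $n-k+2\e<\alpha$, and then $R>1$ with
$R^\e\geq A$. There is a sequence $r_i\to\infty$ such that
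\[
V(Rr_i)\geq R^{\,n-k+2\e}\,V(r_i),
\]
since otherwise iteration would give $\alpha\leq n-k+2\e$. So (\ref{eq:hyp})
holds at each scale $r_i$. Theorem \ref{th:poinc} provides $a_i\in\calA$ with
$\|da_i\|_{L^2(M)}=1$ and $[a_i]_{B(r_i/\Lambda)}\leq\Lambda r_i$, where
$\Lambda$ does not depend on $i$. This contradicts Proposition
\ref{pr:weight}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
Let $\calE\subset L^2\calH^2(M)$ be the space of exact forms, so that
$\dim\calE\leq\lfloor4-\alpha\rfloor$. Let $\calC\subset L^2\calH^2(M)$
consist of the orthogonal projections of smooth, closed, compactly supported
two-forms.

By the Kodaira decomposition, such a form differs from its projection by a
smooth element of the $L^2$ closure of $dC_c^\infty\Omega^1$. This difference
pairs trivially with $H_c^2(M)$, so it is exact by Poincar\'e duality. Thus
$\omega\mapsto[\omega]$ maps $\calC$ onto $I$, with kernel $\calC\cap\calE$.
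In particular $\dim L^2\calH^2(M)\geq\dim I$.

Again by Poincar\'e duality, a form $\omega\in L^2\calH^2(M)$ is orthogonal to
$\calC$ precisely when $*\omega$ is exact. If $I$ is finite dimensional, then
so is $\calC$, and $L^2\calH^2(M)=\calC\oplus*\calE$. Hence
\begin{equation}
\dim L^2\calH^2(M)=\dim I+\dim(\calC\cap\calE)+\dim\calE .
\label{eq:four}
\end{equation}
If $\alpha>3$, then $\calE=0$ and $L^2\calH^2(M)=\calC\cong I$.
\end{proof}

\subsection{Forms of polynomial growth}

\begin{proof}[Proof of Theorem \ref{th:poly}]
Apply Theorem \ref{th:poinc} with $k=n+1$, $\e=1/2$ and $R=A^2$. Condition
(\ref{eq:hyp}) is then automatic. So, with $K=4\Lambda^2$, which depends only
on $n$, and for any $r>0$, the quadratic form
\[
a\longmapsto[a]^2_{B(4r)}-K^2r^2\|da\|^2_{L^2(B(Kr))}
\]
is not positive definite on any space of dimension $n+1$. In a finite
dimensional space of one-forms, it is therefore nonpositive on a subspace of
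codimension at most $n$.

Let $E$ be a space of exact, coclosed two-forms of growth $\nu$, of finite
dimension $m\geq1$, and choose primitives $a_\omega$ linearly in $\omega\in E$.
Put $Q_r(\omega)=\int_{B(r)}|\omega|^2$, and take $r$ large enough that $Q_r$
is positive definite on $E$. Let $b_\omega$ be the component of $a_\omega$
orthogonal to all the forms $dh$ in $L^2(B(4r))$. Then $db_\omega=\omega$ and
$\delta b_\omega=0$, so $b_\omega$ is smooth and $\Delta b_\omega=0$. On a
subspace $E_r\subset E$ of codimension at most $n$ we have
\[
\|b_\omega\|^2_{L^2(B(4r))}\leq K^2r^2\,Q_{Kr}(\omega).
\]

We can now use the trace argument of Li \cite{Li}. By the Bochner formula for
one-forms, $|b_\omega|$ is subharmonic. For $x\in B(2r)$, the map
$\omega\mapsto b_\omega(x)$ on $(E_r,Q_{Kr})$ has rank at most $n$, and by
\S2.3(d) the square of its norm is at most $Cr^2/V(4r)$. So for a
$Q_{Kr}$-orthonormal basis $\{\omega_j\}$ of $E_r$,
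\[
\sum_j\int_{B(2r)}|b_{\omega_j}|^2\leq Cr^2 .
\]
On the other hand, the identity
$\int\chi^2|\omega|^2=\langle b_\omega,\delta(\chi^2\omega)\rangle$, for a
cutoff $\chi$, gives $Q_r(\omega)\leq Cr^{-2}\int_{B(2r)}|b_\omega|^2$. Hence
$\sum_jQ_r(\omega_j)\leq C$. Completing $\{\omega_j\}$ to an orthonormal basis
of $E$ adds at most $n$ to this sum. Thus the trace of $Q_r$ with respect to
$Q_{Kr}$ is at most a constant $C_0(n)$. In a fixed basis of $E$, the
inequality between arithmetic and geometric means gives
\[
\det Q_{Kr}\geq(m/C_0)^m\det Q_r .
\]
Iterating this and using $\det Q_r=O(r^{m\nu})$, we get $m\leq C_0K^\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:five}]
By the Hodge star it is enough to treat degrees at most $n/2$. In degrees $0$
and $1$, \S2.3(d) converts growth $\nu$ into pointwise polynomial growth, and
the result is that of \cite{CM}, \cite{Li}.

Let $n=4$ or $5$, and let $\omega$ be a two-form of growth $\nu$ with
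$\Delta\omega=0$. Integration by parts gives
$\int\chi^2(|d\omega|^2+|\delta\omega|^2)\leq C\int|d\chi|^2|\omega|^2$, so
$d\omega$ and $\delta\omega$ have growth $\nu$. Since $\delta\omega$ is a
harmonic one-form, the condition $\delta\omega=0$ has finite codimension.
Under that condition, $*d\omega$ is closed and coclosed, of degree
$n-3\leq2$. By the case of degree one, or by Theorem \ref{th:poly} and
$b_2(M)<\infty$, the further condition $d\omega=0$ has finite codimension.
The remaining space is finite dimensional, again by Theorem \ref{th:poly}.

For nonnegative sectional curvature, pass to the orientation cover if
necessary. In the noncompact case its Betti numbers are finite by the soul
theorem \cite{CG}, and the compact case is the Hodge theorem.
\end{proof}

\subsection{Closed manifolds}

\begin{proof}[Proof of Theorem \ref{th:gap}]
Constants now depend on $n$, $d_0$ and $v_0$. By Bishop--Gromov,
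$ct^n\leq\vol B(x,t)\leq Ct^n$ for all $x$ and $t\leq1$. So (\ref{eq:hyp})
holds at every point with $k=1$, $\e=1/2$, a sufficiently large $R$, and
$r=1/(R\sqrt n)$. By Theorem \ref{th:poinc} there is a constant $s>0$ such that
\[
[a]_{B(x,10s)}\leq C\|da\|_{L^2(M)}
\]
for every $x\in M$ and every smooth one-form $a$.

Let $a\neq0$ be coexact, and normalize it so that $\|da\|=1$. Choose a maximal
$s$-separated set $\{x_i\}$. It has at most $C$ elements. On each
$B(x_i,10s)$ choose $h_i$ with $\|a-dh_i\|\leq C$. Call $i$ and $j$ adjacent
if $d(x_i,x_j)<4s$. For such a pair, $h_i-h_j$ is defined on both $B(x_i,6s)$
and $B(x_j,6s)$, and both balls contain $B(x_i,2s)$. By \S2.3(c) there are
constants $c_{ij}=-c_{ji}$ with
\[
\|h_i-h_j-c_{ij}\|_{L^2(B(x_i,6s)\cup B(x_j,6s))}\leq C .
\]
If $i,j,l$ are pairwise adjacent, restriction to $B(x_i,2s)$ shows that
$|c_{ij}+c_{jl}+c_{li}|\leq C$. Only finitely many adjacency graphs can occur.
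So by linear algebra there are constants $c'_{ij}=-c'_{ji}$ with
$|c'_{ij}-c_{ij}|\leq C$ and $c'_{ij}+c'_{jl}+c'_{li}=0$ for all such triples.

Let $\{\chi_j\}$ be a partition of unity subordinate to $\{B(x_j,2s)\}$, with
$|d\chi_j|\leq C$. On $B(x_i,2s)$ put $g_i=\sum_j\chi_j(h_j+c'_{ij})$. On
overlaps $g_i-g_l=c'_{il}$, so the forms $dg_i$ define a closed $L^2$ one-form
$b$ on $M$. Moreover $g_i-h_i=\sum_j\chi_j(h_j-h_i+c'_{ij})$ has differential
of $L^2$ norm at most $C$. Hence $\|a-b\|\leq C$. Since $a$ is orthogonal to
$b$, we conclude that $\|a\|\leq C$.

This bounds the spectrum on coexact one-forms from below. The spectrum on
exact one-forms is the positive spectrum on functions, which is bounded below
by \S2.3(c) applied to a ball equal to $M$.

For the last assertion we may pass to the orientation cover. The positive
spectrum in degree $j$ is the union of the coexact spectra in degrees $j$ and
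$j-1$, and $*d$ identifies the coexact spectra in degrees $j$ and $n-1-j$.
When $n\leq4$, this reduces every case to degrees $0$ and $1$.
\end{proof}

\section{Relationship to earlier work}

\noindent{\bf The Hodge theorem of Hausel, Hunsicker and Mazzeo.}
For fibred boundary metrics, \cite{HHM} determines Hodge cohomology exactly,
in all degrees and with no curvature assumption. Theorem \ref{th:L2} retains
one consequence of that description when the asymptotic model is replaced by
the hypothesis $\Ric\geq0$. The last statement of Corollary \ref{cor:four} is
the formula which \cite{HHM} gives in the middle degree for conical ends.
Proposition \ref{pr:weight} is a variant of their injectivity argument; a
similar use of linear growth occurs in Hitchin's vanishing theorem \cite{Hi}.

\medskip
\noindent{\bf Finiteness theorems.}
Carron \cite{Ca1} obtains finite dimensionality in all degrees from a Sobolev
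inequality and an integral bound on the curvature tensor. Chen and Sung
\cite{CS} treat polynomial growth under conditions on the curvature operator,
and Cui \cite{Cu} has recently treated one-forms when some negative Ricci
curvature is allowed. For Ricci-flat four-manifolds, Ozuch \cite{Oz} has shown
that $b_2<\infty$ is equivalent to square integrability of the curvature, and
Li and Zhang \cite{LZ} have classified the asymptotic cones under quadratic
curvature decay. In that case, then, the geometry at infinity is itself under
control. Those arguments use the Einstein equation, and ours do not rely on
them. Our method is specific to degree two, since it treats a two-form as the
curvature of a connection. We have not tried to optimize the dependence on
$\nu$ in Theorem \ref{th:poly}.

\medskip
\noindent{\bf Small eigenvalues.}
Colbois and Courtois \cite{CoCo} proved a lower bound as in Theorem
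\ref{th:gap}, in all degrees, under a two-sided bound on sectional curvature.
Lott \cite{Lo} raised the corresponding question for a lower bound on
sectional curvature. Theorem \ref{th:gap} answers it for one-forms, and for
all forms when $n\leq4$. The proof in \cite{HM} uses convergence to
four-dimensional orbifolds, whereas no limit space appears here.

\medskip
\noindent{\bf Sources of the estimates.}
For closed forms, the count in \S5 is that of Milnor and Anderson, and much
finer local information is given by the Margulis lemma of Kapovitch and
Wilking \cite{KW}. Proposition \ref{pr:LY} is modelled on Li and Yau
\cite{LY}. The horizontal Bochner formula, and the use of the vertical
gradient to absorb its mixed term, appear in the work of Baudoin and Garofalo
\cite{BG}, where the curvature of the distribution is bounded pointwise. We
use the vertical gradient as a multiplier, in the manner of Bernstein and of
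Shi \cite{Sh}. This turns that curvature into a source term, which is why an
$L^2$ bound is enough.

\section{Examples}

\subsection{The Schwarzschild metrics}
For $n\geq4$ let $U=1-r^{3-n}$, $r\geq1$. With the appropriate period for
$\tau$,
\[
g=U\,d\tau^2+U^{-1}dr^2+r^2g_{S^{n-2}}
\]
is a complete Ricci-flat metric on $\RR^2\times S^{n-2}$ with $\alpha=n-1$.
The form $U\,d\tau$ is dual to a Killing field, so it is globally smooth. Its
differential $\omega=(n-3)r^{2-n}dr\wedge d\tau$ is coclosed, because
$*\omega$ is a constant multiple of the volume form of $S^{n-2}$. It is square
integrable, because $\int_1^\infty r^{2-n}dr<\infty$. So equality holds in
Theorem \ref{th:L2}, and the threshold $n-1$ for injectivity is sharp.

\subsection{Four-manifolds}
The Taub--NUT and Schwarzschild four-manifolds both have $\alpha=3$ and $I=0$.
Their Hodge cohomologies have dimensions $1$ and $2$ respectively
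\cite[\S7]{HHM}. In (\ref{eq:four}), $\dim\calE=1$ in both cases, while
$\calC\cap\calE$ is zero for the first and equals $\calE$ for the second. Thus
the upper bound in Corollary \ref{cor:four} is attained.

The Ricci-flat manifolds of Anderson, Kronheimer and LeBrun \cite{AKL} contain
infinitely many disjoint spheres of self-intersection $-2$. For them $I$, and
hence $L^2\calH^2$, is infinite dimensional, so Corollary \ref{cor:five} needs
a topological hypothesis. Theorem \ref{th:L2} still applies to them.

\subsection{Berger spheres}
Shrink the Hopf circles of the round three-sphere to length $t$. The
curvature remains positive and the diameter bounded as $t\to0$. The connection
form is a coexact eigenform, with eigenvalue of order $t^2$. The lower volume
bound in Theorem \ref{th:gap} therefore cannot be removed. This form is the
single exception allowed by Theorem \ref{th:poinc} when one dimension
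collapses.

\end{document}
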